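\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\FC{\mathcal{C}}
\def\ZZ{\mathcal{Z}}
\def\OO{\mathcal{O}}
\def\SS{\mathcal{S}}
\def\Id{\mathrm{Id}}
\def\Hom{\mathrm{Hom}}
\def\conv{\mathrm{conv}}

\begin{document}
\title{Prescribing stretch factors on a fibered face}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stretch factors of the fibrations in a fibered cone of a hyperbolic 3-manifold are bi-Perron units, and the reciprocals of their logarithms lie on a strictly concave function. We prove that any finite collection of them satisfies no other constraint. A cone, finitely many classes in it and their stretch factors can be prescribed simultaneously and exactly, inside the cohomology of one closed hyperbolic 3-manifold. As a consequence, every positive concave homogeneous function on a rational cone is a limit of functions defined by Teichm\"uller polynomials.
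\end{abstract}
\maketitle

\section{Introduction}

A closed hyperbolic 3-manifold $M$ that fibers over the circle and has $b_1(M)\geq 2$ does so in infinitely many ways. The fibrations are the primitive integral points of finitely many open cones in $H^1(M,\R)$, the cones over the \emph{fibered faces} of the Thurston norm ball. Each such point $\beta$ has a pseudo-Anosov monodromy, with stretch factor $\lambda(\beta)>1$. McMullen \cite{Mc} showed that all the stretch factors in one cone are roots of specializations of a single Laurent polynomial, the \emph{Teichm\"uller polynomial} of the face. Lanneau and Valdez \cite{LV} gave an algorithm that computes it from a braid.

This paper deals with the inverse problem: \emph{which numbers can occur together as stretch factors on a fibered face?} Two restrictions are known. The first is arithmetic. By Fried \cite{F85}, a stretch factor $\lambda$ is a \emph{bi-Perron unit}: an algebraic unit $\lambda>1$ whose Galois conjugates $\mu\neq\lambda^{\pm1}$ satisfy $\lambda^{-1}<|\mu|<\lambda$. The second ties different fibrations together. By Fried \cite{F82} and Matsumoto \cite{Ma}, $1/\log\lambda(\beta)$ extends to a strictly concave function on the face. Since all these numbers come from one polynomial with integer coefficients, one might expect further relations between them. We will show that there are none.

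We first fix the setting. Let $\Lambda$ be a free abelian group of rank $n\geq1$ and let $\Lambda^*=\Hom(\Lambda,\Z)$. Let $D\subset\Lambda\otimes\R$ be a closed rational polyhedral cone that has nonempty interior and contains no line. Put
$$
C=\{\alpha\in\Lambda^*\otimes\R \;:\; \alpha>0 \text{ on } D\setminus\{0\}\}.
$$
Every fibered cone has this form.

\begin{definition}
A \emph{slice of type $C$} consists of a closed oriented hyperbolic 3-manifold $M$, a fibered cone $\FC\subset H^1(M,\R)$, and an isomorphism $\iota$ from $\Lambda^*$ onto a direct summand of $H^1(M,\Z)$ whose real extension satisfies $\iota^{-1}(\FC)=C$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\alpha_1,\dots,\alpha_m$ be distinct primitive elements of $\Lambda^*$ that lie in $C$. Let $\lambda_1,\dots,\lambda_m>1$ be real numbers and set $\xi_i=(\log\lambda_i)\,\alpha_i$. There exists a slice of type $C$ with
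$$
\lambda(\iota\alpha_i)=\lambda_i \qquad\text{for } i=1,\dots,m
$$
if and only if, for every $i$,
\begin{enumerate}
\item $\lambda_i$ is a bi-Perron unit, and
\item $\xi_i\notin\conv\{\xi_j : j\neq i\}+\overline{C}$.
\end{enumerate}
In that case, given any $o\in\Lambda$ in the interior of $D$, the slice can be chosen so that the Thurston norm on $C$ is a multiple of $\alpha\mapsto\alpha(o)$.
\end{theorem}

Condition (2) is the form that strict concavity takes on a finite set; Example~\ref{ex:three} spells it out for three classes. The theorem has two consequences. The first says that stretch factors are no obstruction to flow equivalence.

\begin{corollary}\label{cor:finite}
Any finitely many bi-Perron units are the stretch factors of fibrations in a single fibered cone of a single closed hyperbolic 3-manifold. The classes of these fibrations can be taken in a subgroup of rank two.
\end{corollary}

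The second is a converse to the concavity theorem. Write $h$ for the extension of $\log\lambda$ to the fibered cone.

\begin{corollary}\label{cor:dense}
Let $\Psi:C\to(0,\infty)$ be concave and homogeneous of degree one. There is a sequence of slices of type $C$ for which $1/(h\circ\iota)$ converges to $\Psi$ uniformly on compact subsets of $C$.
\end{corollary}

The case $m=1$ of Theorem~\ref{thm:main} is the realization problem of Fried \cite{F85}, in its strong form where one does not pass to a power; see the surveys \cite[\S10]{Mar} and \cite{RZ}. Up to a power, Pankau \cite{Pa} realized Salem numbers, Liechti and Pankau \cite{LP} realized bi-Perron units whose conjugates are real or unimodular, and Kenyon \cite{Ke} realized cubic ones. On surfaces of infinite type, Hillen, Loving and Wu \cite{HLW} recently realized all weak Perron numbers. For the way stretch factors vary over a given face, see Sun \cite{Su} and Landry, Minsky and Taylor \cite{LMT}. We know of no earlier result that prescribes the stretch factors of several fibrations of one manifold.

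Our manifolds are mapping tori of maps given by Thurston's construction \cite{Th88}, which is also the tool of \cite{Pa,LP}. The difference is that we do not prescribe the stretch factor of the map itself, but those of \emph{other} fibrations of its mapping torus. They are governed by a matrix of Laurent polynomials with nonnegative coefficients. We first find such a matrix with real coefficients, and then round it to integers. Using positivity to make room for rounding is an idea that goes back to Lind \cite{Li}; see also \cite{Th14}.

The theorem has limits. Our manifolds have first Betti number larger than $n$, and we do not know whether $\iota$ can be made surjective. We prescribe finitely many values of $h$ exactly, but not the whole function. The fibers have very large genus, so nothing follows for the minimal stretch factor in a given genus.

\subsection*{Reader's guide}
In Section~\ref{sec:background} we collect the facts we need about fibered faces and show that conditions (1) and (2) are necessary. Section~\ref{sec:formula} gives a determinant formula for the stretch factors on the fibered face of a square-tiled surface. Section~\ref{sec:matrix} is purely algebraic and produces a matrix with prescribed Perron--Frobenius eigenvalues. In Section~\ref{sec:proof} we turn this matrix into a closed surface and finish the proof of Theorem~\ref{thm:main}. Section~\ref{sec:examples} contains an example and the proofs of the corollaries.

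\section{Fibered faces and their stretch factors}\label{sec:background}

\subsection{The entropy function}
Let $M$ be a closed oriented hyperbolic 3-manifold and let $\FC\subset H^1(M,\R)$ be an open fibered cone \cite{Th86}. It is convex. Fix one fibration in $\FC$ and consider the suspension flow of its pseudo-Anosov monodromy. We use the following two theorems.

\begin{theorem}[Fried {\cite[expos\'e 14]{FLP}}]\label{thm:flow}
Every primitive integral class in $\FC$ is dual to a connected cross-section of the flow. The first return map is the pseudo-Anosov monodromy of that class, and its invariant foliations are cut out by the suspended foliations.
\end{theorem}

\begin{theorem}[\cite{F82,Ma}; see also \cite{Mc}]\label{thm:concave}
The function $\log\lambda$ on primitive integral classes extends to a continuous function $h:\FC\to(0,\infty)$ with $h(t\beta)=h(\beta)/t$ for $t>0$. It tends to infinity at the boundary of $\FC$. The function $1/h$ is concave, and strictly concave along every segment that is not contained in a line through the origin.
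\end{theorem}

\subsection{The conditions are necessary}
Suppose that we have a slice as in Theorem~\ref{thm:main}. Condition (1) is the theorem of Fried quoted in the introduction.

For (2), let $\Psi=1/(h\circ\iota)$, so that $\Psi(\xi_i)=1$ for all $i$. Assume that $\xi_i=x+c$, where $c\in\overline C$ and $x=\sum_{j\neq i}t_j\xi_j$ is a convex combination. The function $t\mapsto\Psi(x+tc)$ is positive and concave on $[0,\infty)$, hence nondecreasing. No two of the $\xi_j$ are proportional. So if at least two of the $t_j$ are positive, then $\Psi(\xi_i)\geq\Psi(x)>1$. Otherwise $x=\xi_j$ for some $j\neq i$, and $c$ is not a multiple of $x$. Then $t\mapsto\Psi(x+tc)$ is strictly concave, hence strictly increasing, and again $\Psi(\xi_i)>1$. Both cases are contradictory, so (2) holds.

\section{Square-tiled surfaces and a determinant formula}\label{sec:formula}

\subsection{The setting}
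Let $\Sigma$ be a closed connected surface of genus at least two, tiled by finitely many squares that are glued by translations. Let $\mathsf A$ be the set of its horizontal cylinders of height one, and $\mathsf B$ the set of its vertical cylinders of width one. We use the same letter for a cylinder and for its core curve. Each square lies in exactly one $a\in\mathsf A$ and one $b\in\mathsf B$, and all crossings of core curves have the same sign. We assume that the matrix counting the squares of $a\cap b$ has largest singular value $\nu>2$.

Let $T_{\mathsf A}$ and $T_{\mathsf B}$ be the products of the right Dehn twists in the horizontal and in the vertical cylinders, and let $\psi=T_{\mathsf A}T_{\mathsf B}$. Following Thurston \cite{Th88}, replace the squares by rectangles whose sides are given by the positive singular vectors. The two multitwists become affine maps that fix all the vertices of the tiling, and the derivative of $\psi$ has trace $2-\nu^2<-2$. Thus $\psi$ is pseudo-Anosov, its foliations are orientable, and it reverses their orientations.

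Let $M$ be the mapping torus of $\psi$. It is hyperbolic by Thurston's theorem. Let $\beta_0\in H^1(M,\Z)$ be the class of this fibration and $\FC$ the fibered cone containing it. The suspended foliations have orientation character
$$
\varepsilon=(-1)^{\beta_0}:H_1(M,\Z)\to\{\pm1\}.
$$

\begin{lemma}\label{lem:homology}
Let $\beta\in\FC$ be an integral class. For $0<|\zeta|<1$ consider the character $\chi=\varepsilon\,\zeta^{\beta}$ of $H_1(M,\Z)$. Then $H_1(M,\C_\chi)\neq0$ if $\zeta=e^{-h(\beta)}$, and $H_1(M,\C_\chi)=0$ if $|\zeta|<e^{-h(\beta)}$.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\beta$ is primitive. Let $S$ be its fiber, $\varphi$ its monodromy, and $\lambda=e^{h(\beta)}$. Let $\hat S\to S$ be the double cover, possibly disconnected, defined by $\varepsilon$. Lifting the flow gives a lift $\hat\varphi$ of $\varphi$. By Theorem~\ref{thm:flow}, the foliations of $\hat\varphi$ are given by two closed 1-forms. These forms are anti-invariant under the deck involution, and $\hat\varphi$ multiplies them by $\lambda$ and $\lambda^{-1}$. They are nonzero in cohomology because their product has nonzero integral. Hence $\lambda^{\pm1}$ are eigenvalues of $\hat\varphi$ on the anti-invariant part $H_1(S,\C_\varepsilon)$ of $H_1(\hat S,\C)$. All eigenvalues have modulus in $[\lambda^{-1},\lambda]$, since the growth of $\hat\varphi^{\pm1}$ on homology is at most $\lambda$. As $\chi$ is nontrivial, the Wang sequence of the fibration shows that $H_1(M,\C_\chi)\neq0$ exactly when $\zeta^{-1}$ is one of these eigenvalues.
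\end{proof}

\subsection{Labellings}
A \emph{labelling} assigns to each square $e$ an element $\delta(e)$ of an abelian group. The union of the core curves is a spine for the complement of the vertices in $\Sigma$. Given a loop in this spine, add $\delta(e)$ each time it turns from horizontal to vertical in the square $e$, and subtract $\delta(e)$ each time it turns from vertical to horizontal. We call $\delta$ \emph{closed} if the total is zero for the loop around each vertex. A closed labelling defines a homomorphism $\delta_*$ on $H_1(\Sigma,\Z)$. It vanishes on the core curves, so it is $\psi$-invariant.

Let $\gamma\subset M$ be the closed orbit through some vertex. For a closed rational labelling $\delta$ and $f\in\Q$, let $\beta(\delta,f)\in H^1(M,\Q)$ be the class that restricts to $\delta_*$ on $\Sigma$ and has value $f$ on $\gamma$. It is linear in $(\delta,f)$, and $\beta(0,1)=\beta_0$. For $s>0$ define a nonnegative matrix $K(s)$, indexed by $\mathsf A\sqcup\mathsf B$, by
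$$
K(s)_{ab}=\sum_{e\subset a\cap b}e^{-s(f/2+\delta(e))},\qquad
K(s)_{ba}=\sum_{e\subset a\cap b}e^{-s(f/2-\delta(e))}
\qquad(a\in\mathsf A,\ b\in\mathsf B),
$$
all other entries being zero. We write $\rho$ for the spectral radius.

\begin{proposition}\label{prop:formula}
Suppose that $|\delta(e)|<f/2$ for every square $e$. Then $\beta=\beta(\delta,f)$ belongs to $\FC$, its Thurston norm is $|\chi(\Sigma)|\,f$, and $h(\beta)$ is the largest $s>0$ such that
\begin{equation}\label{eq:formula}
\rho(K(s))=1+e^{-sf}.
\end{equation}
\end{proposition}

\begin{proof}
After scaling, we may assume that $f/2$ and all the $\delta(e)$ are integers.

\emph{Step 1: twisted homology.} Let $\chi=\varepsilon\zeta^\beta$ with $0<|\zeta|<1$. Its restriction to $\Sigma$ is $\zeta^{\delta_*}$, and $u:=\chi(\gamma)=-\zeta^f$. Let $V=H_1(\Sigma,\C_\chi)$. The core curves lift to closed curves in the cover of $\Sigma$ defined by $\delta_*$. We lift $T_{\mathsf A}$ and $T_{\mathsf B}$ to the products of the twists in all the lifted cylinders, so that the lifted vertices are fixed. On $V$ they act by
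$$
T_{\mathsf A}=\Id+i_{\mathsf A}j_{\mathsf A},\qquad T_{\mathsf B}=\Id+i_{\mathsf B}j_{\mathsf B}.
$$
Here $i_{\mathsf A}:\C^{\mathsf A}\to V$ sends the basis to the core curves, $j_{\mathsf A}:V\to\C^{\mathsf A}$ records the twisted intersection numbers with them, and likewise for $\mathsf B$. We have $j_{\mathsf A}i_{\mathsf A}=0$ and $j_{\mathsf B}i_{\mathsf B}=0$. Put $\Omega(\zeta)_{ab}=\sum_{e\subset a\cap b}\zeta^{\delta(e)}$. All crossings have the same sign and the intersection form is skew. So, for suitable lifts of the core curves, $(j_{\mathsf A}i_{\mathsf B})(j_{\mathsf B}i_{\mathsf A})$ is the matrix $-\Omega(\zeta)\Omega(\zeta^{-1})^{t}$ or its transpose. Now
$$
u\,\Id-T_{\mathsf A}T_{\mathsf B}=T_{\mathsf A}\bigl((u-1)\Id-u\,i_{\mathsf A}j_{\mathsf A}-i_{\mathsf B}j_{\mathsf B}\bigr).
$$
Two products $XY$ and $YX$ have the same nonzero eigenvalues, and $u\neq1$. Hence $u$ is an eigenvalue of $\psi$ on $V$ if and only if $u-1$ is an eigenvalue of
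$$
\begin{pmatrix}0&u\,j_{\mathsf A}i_{\mathsf B}\\ j_{\mathsf B}i_{\mathsf A}&0\end{pmatrix},
$$
that is, if and only if $(u-1)^2/u$ is an eigenvalue of $-\Omega(\zeta)\Omega(\zeta^{-1})^t$. This condition does not change when $u$ is replaced by $u^{-1}$. The Wang sequence of the fibration $\beta_0$ therefore gives
\begin{equation}\label{eq:det}
H_1(M,\C_\chi)\neq0\iff
\det\bigl((1+\zeta^f)^2\,\Id-\zeta^f\,\Omega(\zeta)\Omega(\zeta^{-1})^t\bigr)=0 .
\end{equation}
For $\zeta=e^{-s}$, this says that $1+e^{-sf}$ is an eigenvalue of $K(s)$.

\emph{Step 2: the formula, assuming $\beta\in\FC$.} By Lemma~\ref{lem:homology} and \eqref{eq:det}, the number $1+e^{-sf}$ is an eigenvalue of $K(s)$ for $s=h(\beta)$ and for no larger $s$. The spectral radius of $K(s)$ is an eigenvalue, so \eqref{eq:formula} has no solution $s>h(\beta)$. Since $K(s)\to0$ as $s\to\infty$, it follows that $\rho(K(s))<1+e^{-sf}$ for all $s>h(\beta)$. At $s=h(\beta)$ we get $\rho(K(s))\leq1+e^{-sf}$ by continuity, and equality holds because the right-hand side is an eigenvalue.

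\emph{Step 3: $\beta\in\FC$.} For $t\in[0,1]\cap\Q$, the class $\beta_t=(1-t)\beta_0+t\beta$ has data $\delta_t=t\delta$ and $f_t=1-t+tf$. There is $c>0$ such that $f_t/2-|\delta_t(e)|\geq c$ for all $t$ and $e$. If $\beta_t\in\FC$, then Step 2 gives $1\leq Ne^{-c\,h(\beta_t)}$, where $N$ is the number of squares. So $h$ is bounded on the part of the segment $[\beta_0,\beta]$ that lies in $\FC$. By Theorem~\ref{thm:concave}, the segment does not reach the boundary of $\FC$.

\emph{Step 4: the norm.} Each singular orbit passes through a vertex. It differs from $\gamma$ in homology by a combination of core curves, so $\beta$ has value $f$ on it. A cross-section dual to $\beta$ therefore has $f$ singularities for each singularity of $\psi$, with the same number of prongs. By the Euler--Poincar\'e formula its Euler characteristic is $f\,\chi(\Sigma)$, and fibers minimize the norm.
\end{proof}

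\begin{remark}
The determinant in \eqref{eq:det} does for us the work of the Teichm\"uller polynomial; see \cite[\S7]{Mc} for the relation between that polynomial and homology. It is a twisted form of the classical link between products of positive Dehn twists and Coxeter elements, for which see \cite{Hi,Le}. It matters that all twists have the same sign. With opposite signs one is in Penner's construction, which cannot produce Galois conjugates on the unit circle \cite{SS}.
\end{remark}

\section{A matrix with prescribed eigenvalues}\label{sec:matrix}

From now on we assume conditions (1) and (2) of Theorem~\ref{thm:main}, and we fix $o\in\Lambda$ in the interior of $D$. We write elements of the group ring $\R[\Lambda]$ as Laurent polynomials $\sum c_gz^g$ and regard them as functions of $z\in\Hom(\Lambda,\C^*)$. We put $P^*(z)=P(z^{-1})$ and $y=z^o$. For a finite set $\SS\subset\Lambda$, the space $\R[\SS]$ consists of the polynomials supported in $\SS$. Let $z_i$ be the point defined by
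$$
z_i^{\,g}=\lambda_i^{-\alpha_i(g)}=e^{-\xi_i(g)} .
$$

\begin{proposition}\label{prop:matrix}
There are arbitrarily large integers $q$ for which there exists a $2\times2$ matrix $H$ over $\Z[\Lambda]$ with the following properties.
\begin{enumerate}
\item[(a)] $H(z^{-1})^t=H(z)$, and every nonzero coefficient of $H$ is at least $8$. The support of each entry contains $0$ and a basis of $\Lambda$.
\item[(b)] Every exponent $g$ that occurs in $H$ satisfies $qo\pm g\in D\setminus\{0\}$. Each extreme ray of $D$ contains $qo+g$ for some exponent $g$ of $H_{11}$.
\item[(c)] For each $i$, the matrix $H(z_i)$ has a positive eigenvector with eigenvalue $y(z_i)^q+y(z_i)^{-q}$.
\end{enumerate}
\end{proposition}

An identity such as (c) has to hold at all Galois conjugates of $z_i$. At most of them, the value $y^q+y^{-q}$ is far smaller than the terms of $H$, so these terms must cancel. We arrange this by taking an eigenvector that is close to $(1,1)$ at the points $z_i^{\pm1}$ and close to $(1,-1)$ at the other conjugates.

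\subsection{The interpolation points}
Let $\ZZ$ be the finite set of points $z=\mu^{-\alpha_i}$, that is $z^g=\mu^{-\alpha_i(g)}$, where $1\leq i\leq m$ and $\mu$ is a Galois conjugate of $\lambda_i$ or of $\lambda_i^{-1}$. No such $\mu$ is a root of unity, and the $\alpha_i$ are primitive and pairwise independent. So a point of $\ZZ$ determines the pair $(i,\mu)$. We call the points $z_i^{\pm1}$ \emph{extreme} and the other points \emph{inner}. By condition (1), at an inner point we have
\begin{equation}\label{eq:inner}
\lambda_i^{-1}<|\mu|<\lambda_i .
\end{equation}

Let $\OO$ be the ring of functions on $\ZZ$ given by elements of $\Z[\Lambda]$. Its values are algebraic integers, so it is a finitely generated abelian group. The set $\ZZ$ is stable under the Galois group and under inversion. Hence $\OO_\R=\OO\otimes\R$ is the algebra of all functions $\phi:\ZZ\to\C$ with $\phi(\bar z)=\overline{\phi(z)}$, the subalgebra $\OO_\Q=\OO\otimes\Q$ is dense in it, and $*$ acts on both.

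Identify $\Lambda$ with $\Z^n$. Fix a box $W=\{-r,\dots,r\}^n$, with $r\geq1$, whose monomials generate $\OO$ as an abelian group. Fix a linear right inverse $E:\OO_\R\to\R[W]$ of the evaluation map, and put $\omega=\sum_{g\in W}z^g$. Note that $\omega^*=\omega$.

\begin{lemma}\label{lem:theta}
There exist $\vartheta\in\OO_\Q$ and $\omega'\in\R[W]$ such that $\vartheta\vartheta^*=1$, each $\vartheta(z_i)$ is positive, the coefficient of $z^g$ in $\omega'$ is at least $1/2$ for every $g\in W$, and
$$
\omega+\vartheta\omega'=
\begin{cases}2\omega&\text{at the extreme points,}\\ 0&\text{at the inner points.}\end{cases}
$$
\end{lemma}

\begin{proof}
Let $\eta_0\in\OO_\R$ be equal to $1$ at the extreme points and to $y-y^{-1}$ at the inner points. It vanishes nowhere, and $\kappa=\eta_0^*/\eta_0$ equals $1$ at the extreme points and $-1$ at the inner points. Take $\eta\in\OO_\Q$ close to $\eta_0$ and set
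$$
\vartheta=\eta^*/\eta,\qquad \omega'=\omega+E\bigl((\kappa\vartheta^{-1}-1)\,\omega\bigr).
$$
Then $\vartheta\vartheta^*=1$, and $\omega+\vartheta\omega'=(1+\kappa)\omega$ on $\ZZ$. As $\eta$ tends to $\eta_0$, the function $\vartheta$ tends to $\kappa$ and the polynomial $\omega'$ tends to $\omega$. Finally $\vartheta(z_i)$ is real because $z_i$ is real.
\end{proof}

Fix such $\vartheta$ and $\omega'$, and define a linear map
$$
\Phi:\R[\Lambda]^2\to\OO_\R,\qquad \Phi(Y,B)=Y+Y^*+\vartheta B .
$$

\subsection{Rounding}
Call a subset of $\Lambda=\Z^n$ \emph{connected} if it is connected for the nearest neighbour relation.

\begin{lemma}\label{lem:round}
There is a constant $c_0$ with the following property. Let $\Gamma\subset\Lambda$ be a finite connected set containing $0$, and let $\SS=\Gamma+W$. Let $Y,B\in\R[\SS]$, and suppose that $\Phi(Y,B)=P+P^*$ for some $P\in\OO$. Then there are $Y',B'\in\R[\SS]$ with integer coefficients such that $\Phi(Y',B')=\Phi(Y,B)$, and all coefficients of $Y'-Y$ and $B'-B$ are at most $c_0|\Gamma|$ in absolute value.
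\end{lemma}

\begin{proof}
For each $g\in W$ and each signed unit vector $b$, choose an integral $p_{g,b}\in\R[W]$ that agrees with $z^{g+b}$ on $\ZZ$. If $x$ and $x+b$ both lie in $\Gamma$, then the polynomial $z^x(z^{g+b}-p_{g,b})$ is supported in $\SS$ and vanishes on $\ZZ$. Placed in either argument of $\Phi$, it gives an integral vector in $\ker\Phi$.

Take a spanning tree of $\Gamma$ rooted at $0$ and remove its leaves one at a time. This shows that, modulo real combinations of the vectors above, every element of $\R[\SS]^2$ is congruent to an element of $\R[W]^2$. The kernel of $\Phi$ on $\R[W]^2$ is a rational subspace, since $\vartheta\in\OO_\Q$, and it does not depend on $\Gamma$. Fix an integral basis for it. Altogether, the kernel of $\Phi$ on $\R[\SS]^2$ is spanned by $O(|\Gamma|)$ integral vectors with entries bounded independently of $\Gamma$.

Now choose an integral $Y_0\in\R[W]$ that represents $P$. Then $(Y-Y_0,B)$ lies in this kernel. Write it as a real combination of the spanning vectors, replace each coefficient by its integer part, and add back $(Y_0,0)$.
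\end{proof}

\subsection{Proof of Proposition~\ref{prop:matrix}}
By condition (2) we can strictly separate $\xi_j$ from the closed convex set $\conv\{\xi_i:i\neq j\}+\overline C$. The separating vector lies in $D$. After perturbing and scaling it, we obtain $v_j\in\Lambda$ in the interior of $D$ such that
\begin{equation}\label{eq:exposed}
\xi_j(v_j)<\xi_i(v_j)\qquad\text{for all } i\neq j .
\end{equation}
(If $m=1$, take $v_1=o$.) Let $d_1,\dots,d_p\in\Lambda$ span the extreme rays of $D$. Fix an integer $k$ so large that all the vectors $2ko-v_j$ and $2ko-d_l$ lie in the interior of $D$, and
\begin{equation}\label{eq:deep}
\xi_j(v_j)<\xi_i(2ko-v_j)\qquad\text{for all } i,j .
\end{equation}
Let $L$ be a large integer, and put
$$
q=kL,\qquad g_j=Lv_j-qo .
$$
In what follows, the constants in $O(\cdot)$ and the positive constants denoted by $c$ do not depend on $L$.

\emph{Step 1: the main terms.} Set
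$$
c_j=\frac{e^{L\xi_j(v_j)}}{2\,\omega(z_j)},\qquad X=\sum_{j=1}^m c_j\,(z^{g_j}+z^{-g_j}).
$$
We have
$$
z_i^{\,g_j}=e^{\xi_i(qo)}\,e^{-L\xi_i(v_j)},\qquad z_i^{-g_j}=e^{\xi_i(qo)}\,e^{-L\xi_i(2ko-v_j)} .
$$
By \eqref{eq:exposed} and \eqref{eq:deep}, the term $c_iz^{g_i}$ dominates $X$ at $z_i$, and all other terms are exponentially smaller. Since $\omega X$ is invariant under $*$, Lemma~\ref{lem:theta} gives
\begin{equation}\label{eq:main}
\omega X+\vartheta\omega'X=
\begin{cases}
e^{\xi_i(qo)}\bigl(1+O(e^{-cL})\bigr)&\text{at } z_i^{\pm1},\\
0&\text{at the inner points.}
\end{cases}
\end{equation}

\emph{Step 2: room for rounding, and the boundary terms.} Choose a connected set $\Gamma=-\Gamma$ with $O(L)$ elements that contains $0$ and all the $\pm g_j$, and stays within bounded distance of the union of the segments $[-g_j,g_j]$. Put $\SS=\Gamma+W$ and
$$
T=L^2\sum_{g\in\SS}z^g,\qquad G=8\sum_{l=1}^p z^{Ld_l-qo} .
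$$
The segment $qo+[-g_j,g_j]$ equals $L\,[v_j,\,2ko-v_j]$, and $[v_j,\,2ko-v_j]$ is a compact subset of the interior of $D$. Hence, for large $L$, every exponent $g$ of $T$ or $G$ satisfies
\begin{equation}\label{eq:support}
qo\pm g\in D\setminus\{0\}\qquad\text{and}\qquad\alpha_i(qo\pm g)\geq cL\quad\text{for all } i .
\end{equation}
Define
$$
Y=\tfrac12\,\omega X+T,\qquad B_1=\omega'X+T,\qquad
\Delta=y^q+y^{-q}-G-G^*-\Phi(Y,B_1)\in\OO_\R .
$$

We now bound the error $\Delta$. Let $z=\mu^{-\alpha_i}\in\ZZ$ with $|\mu|\geq1$. For an exponent $g$ of $T$ or $G$ we have
$$
|z^{\pm g}|=|\mu|^{\alpha_i(qo)}\,|\mu|^{-\alpha_i(qo\pm g)} .
$$
The coefficients of $T$ and $G$ add up to $O(L^3)$. Using \eqref{eq:main} and \eqref{eq:support} we obtain
\begin{equation}\label{eq:error}
|\Delta(z^{\pm1})|=
\begin{cases}
O(e^{-cL})\;\lambda_i^{\alpha_i(qo)}&\text{if } \mu=\lambda_i,\\
O(L^3)\;|\mu|^{\alpha_i(qo)}&\text{otherwise.}
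\end{cases}
\end{equation}

\emph{Step 3: an exact real solution.} Write $\Delta=\sum_i(\Delta_i^++\Delta_i^-)$, where $\Delta_i^+$ is supported on the points $\mu^{-\alpha_i}$ with $|\mu|\geq1$, and $\Delta_i^-$ on those with $|\mu|<1$. These functions belong to $\OO_\R$. Put
$$
B_2=\sum_{i=1}^m\Bigl(z^{g_i}\,E\bigl(\vartheta^{-1}z^{-g_i}\Delta_i^+\bigr)+z^{-g_i}\,E\bigl(\vartheta^{-1}z^{g_i}\Delta_i^-\bigr)\Bigr),
$$
so that $\vartheta B_2=\Delta$ on $\ZZ$.

For $z=\mu^{-\alpha_i}$ we have $|z^{-g_i}|=|\mu|^{L\alpha_i(v_i)-\alpha_i(qo)}$. By \eqref{eq:error}, each value of $z^{-g_i}\Delta_i^+$ and of $z^{g_i}\Delta_i^-$ is therefore either
$$
O(e^{-cL})\,\lambda_i^{L\alpha_i(v_i)}\qquad\text{or}\qquad O(L^3)\,|\mu|^{L\alpha_i(v_i)}\ \text{ with } 1\leq|\mu|<\lambda_i ,
$$
where the last inequality is \eqref{eq:inner}. In both cases the value is $o(c_i)$, because $c_i$ is a constant multiple of $\lambda_i^{L\alpha_i(v_i)}$. So the $i$-th summand of $B_2$ is supported in $(g_i+W)\cup(-g_i+W)$ and has coefficients $o(c_i)$. On that set, the $i$-th summand $c_i\,\omega'(z^{g_i}+z^{-g_i})$ of $\omega'X$ has coefficients at least $c_i/2$. Hence $\omega'X+B_2$ has nonnegative coefficients for large $L$.

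Put $B=B_1+B_2$. Then $Y$ and $B$ are supported in $\SS$, all their coefficients on $\SS$ are at least $L^2$, and
$$
\Phi(Y,B)=(y^q-G)+(y^q-G)^* .
$$

\emph{Step 4: an exact integral solution.} Apply Lemma~\ref{lem:round} with $P=y^q-G$. The coefficients change by $O(L)$. So for large $L$ we obtain integral polynomials $Y'$ and $B'$, supported in $\SS$, whose coefficients on $\SS$ are all at least $8$. With $A'=Y'+Y'^*+G+G^*$ they satisfy
\begin{equation}\label{eq:scalar}
A'+\vartheta B'=y^q+y^{-q}\qquad\text{on }\ZZ .
\end{equation}
Define
$$
H=\begin{pmatrix}A'&B'\\ B'^*&A'\end{pmatrix}.
$$
Property (a) holds because $A'^*=A'$ and $W\subset\SS$. Property (b) follows from \eqref{eq:support} and the definition of $G$. Applying $*$ to \eqref{eq:scalar} and multiplying by $\vartheta$ gives $B'^*+\vartheta A'=(y^q+y^{-q})\vartheta$. Together with \eqref{eq:scalar}, this says that
$$
H\begin{pmatrix}1\\ \vartheta\end{pmatrix}=(y^q+y^{-q})\begin{pmatrix}1\\ \vartheta\end{pmatrix}\qquad\text{on }\ZZ .
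$$
Since $\vartheta(z_i)>0$, property (c) follows. \qed

\section{Proof of the main theorem}\label{sec:proof}

Let $q$ and $H$ be given by Proposition~\ref{prop:matrix}. We take $q$ so large that
\begin{equation}\label{eq:qlarge}
f_i\,\lambda_i^{-f_i}<1\qquad\text{for all } i,\quad\text{where } f_i=2q\,\alpha_i(o).
\end{equation}

\subsection{From the matrix to a surface}

\begin{lemma}\label{lem:surface}
There is a closed connected square-tiled surface $\Sigma$ of genus at least two, with two horizontal cylinders $a_1,a_2$, two vertical cylinders $b_1,b_2$, and a closed labelling $\delta$ with values in $\Lambda$, such that
$$
H_{jl}=\sum_{e\subset a_j\cap b_l}z^{\delta(e)}\qquad(j,l\in\{1,2\}).
$$
The homomorphism $\delta_*:H_1(\Sigma,\Z)\to\Lambda$ is onto.
\end{lemma}

\begin{proof}
For each nonzero term $Nz^g$ of each entry $H_{jl}$, take $N$ squares indexed by $\Z/N\Z$. Glue the square $t+1$ both to the right of and on top of the square $t$. The result is a torus with one horizontal cylinder, one vertical cylinder and $N$ vertices. We say that it has \emph{type} $(j,l)$, and we give all its squares the label $g$. Mark the left sides of the squares $0$ and $2$, and the bottom sides of the squares $4$ and $6$. Since $N\geq8$, these four edges have eight distinct endpoints.

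For each $j$, list the tori whose type has first index $j$. For every two consecutive tori in the list, slit the second marked vertical edge of the former and the first marked vertical edge of the latter, and reglue crosswise. This joins their horizontal cylinders into a single cylinder $a_j$, and it does not affect the vertical cylinders. In the same way, use the marked horizontal edges to join the vertical cylinders of the tori with second index $l$ into a single cylinder $b_l$.

The resulting surface $\Sigma$ is closed. It is connected because all four entries of $H$ are nonzero. It has cone points at the ends of the slits, so its genus is at least two. The squares of $a_j\cap b_l$ are those of the tori of type $(j,l)$, which gives the formula for $H_{jl}$.

Each vertex of a torus is the endpoint of at most one slit. Hence the loop around a vertex of $\Sigma$ either makes four turns in one torus, or four turns in one torus followed by four in another. The turns alternate in sign, and the label is constant on each torus. So $\delta$ is closed.

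If $e$ and $e'$ are squares of $a_1\cap b_1$, there is a loop that follows $a_1$ from $e'$ to $e$ and returns along $b_1$. Its image under $\delta_*$ is $\delta(e)-\delta(e')$. These differences generate $\Lambda$ by property (a).
\end{proof}

\subsection{The slice}
The entries of the intersection matrix of $\Sigma$ are at least $8$, so $\nu>2$ and Section~\ref{sec:formula} applies. Let $M$ and $\FC$ be as in that section. For $\alpha\in\Lambda^*$ define
$$
\iota(\alpha)=\beta\bigl(\alpha\circ\delta,\ 2q\,\alpha(o)\bigr).
$$
The map $\iota$ is dual to a homomorphism $H_1(M,\Z)\to\Lambda$ that extends $\delta_*$ and is therefore onto. So $\iota$ is an isomorphism onto a direct summand of $H^1(M,\Z)$.

Let $\alpha\in C$ be rational and put $f=2q\,\alpha(o)$. By property (b) we have $|\alpha(\delta(e))|<f/2$ for every square $e$. Proposition~\ref{prop:formula} shows that $\iota\alpha\in\FC$, and that its Thurston norm is $2q\,|\chi(\Sigma)|\,\alpha(o)$. Since $\FC$ is convex, $\iota(C)\subset\FC$. By property (a), the matrix attached to $\iota\alpha$ is
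\begin{equation}\label{eq:K}
K(s)=e^{-sf/2}\begin{pmatrix}0&H(z)\\ H(z)&0\end{pmatrix},\qquad\text{where } z^g=e^{-s\alpha(g)} .
\end{equation}

\subsection{The cone}
Let $g$ be an exponent of $H_{11}$ such that $d=qo+g$ lies on an extreme ray of $D$. For rational $\alpha\in C$, formula \eqref{eq:K} gives $\rho(K(s))\geq8e^{-s\alpha(d)}$. At $s=\log4/\alpha(d)$ this is at least $2$, which exceeds $1+e^{-sf}$. So \eqref{eq:formula} has a larger solution, and
$$
h(\iota\alpha)\geq\frac{\log4}{\alpha(d)} .
$$
By property (b), every point of $\partial C$ vanishes on one of these vectors $d$. Hence $h\circ\iota$ is unbounded near every point of $\partial C$. As $h$ is continuous on $\FC$, the convex set $\iota^{-1}(\FC)$ does not meet $\partial C$. It contains $C$, so it equals $C$. We have thus built a slice of type $C$.

\subsection{The stretch factors}
Take $\alpha=\alpha_i$ and $s_i=\log\lambda_i$. At $s=s_i$, the point $z$ in \eqref{eq:K} is $z_i$. A positive eigenvector of a nonnegative matrix belongs to its spectral radius. So property (c) gives
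$$
\rho(K(s_i))=e^{-s_if_i/2}\bigl(e^{-s_if_i/2}+e^{s_if_i/2}\bigr)=1+e^{-s_if_i},
$$
and $s_i$ solves \eqref{eq:formula}.

It remains to exclude larger solutions. The entries of $K(s)$ are sums of terms $e^{-s\alpha_i(qo\pm g)}$, and each $\alpha_i(qo\pm g)$ is a positive integer. Therefore
$$
\log\rho(K(s))\leq\log\rho(K(s_i))-(s-s_i)\qquad\text{for } s\geq s_i .
$$
On the other hand, for $s\geq s_i$ the derivative of $\log(1+e^{-sf_i})$ is at least $-f_i\lambda_i^{-f_i}$, which exceeds $-1$ by \eqref{eq:qlarge}. So $\rho(K(s))<1+e^{-sf_i}$ for all $s>s_i$. By Proposition~\ref{prop:formula}, $h(\iota\alpha_i)=\log\lambda_i$. The class $\iota\alpha_i$ is primitive, so it is a fibration with stretch factor $\lambda_i$. This ends the proof of Theorem~\ref{thm:main}. \qed

\section{An example and two consequences}\label{sec:examples}

\begin{example}\label{ex:three}
Let $C$ be the open positive quadrant in $\R^2$, and take $\alpha_1=(2,1)$, $\alpha_2=(1,2)$ and $\alpha_3=(1,1)$. Three bi-Perron units are the stretch factors of these classes in some slice of type $C$ if and only if
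$$
\lambda_1<\lambda_3,\qquad\lambda_2<\lambda_3,\qquad
\frac1{\log\lambda_1}+\frac1{\log\lambda_2}<\frac3{\log\lambda_3}.
$$
These inequalities follow from strict concavity, as in Section~\ref{sec:background}, because $\alpha_1-\alpha_3$ and $\alpha_2-\alpha_3$ lie in $\overline C$ and $\alpha_1+\alpha_2=3\alpha_3$. Conversely, write $h_i=\log\lambda_i$. The inequalities imply $h_1<2h_2$ and $h_2<2h_1$. The vectors
$$
v_1=(0,1),\qquad v_2=(1,0),\qquad v_3=\Bigl(\frac2{h_1}-\frac1{h_2},\ \frac2{h_2}-\frac1{h_1}\Bigr)
$$
then lie in $D$ and satisfy \eqref{eq:exposed}, which gives condition (2).
\end{example}

Condition (2) is an open condition on $(\xi_1,\dots,\xi_m)$, and it is preserved when all the $\xi_i$ are multiplied by the same positive number. We use this in both proofs below.

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Let $C$ be the open positive quadrant in $\R^2$. Distinct points $p_1,\dots,p_m$ of $C$ on the hyperbola $x_1x_2=1$ satisfy condition (2). For large $N$ there is a primitive integral vector $\alpha_i$ within distance $o(N)$ of $Np_i/\log\lambda_i$; for instance, take its first coordinate to be a prime that does not divide the second. Then $(\log\lambda_i)\alpha_i/N$ tends to $p_i$, so Theorem~\ref{thm:main} applies for large $N$.
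\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Add to $\Psi$ a small multiple of $\bigl(\alpha(d_1)\cdots\alpha(d_p)\bigr)^{1/p}$, where $d_1,\dots,d_p$ span the extreme rays of $D$. By a diagonal argument, we may then assume that $\Psi$ is strictly concave along every segment that is not contained in a line through the origin.

Enumerate the primitive integral points of $C$ as $\alpha_1,\alpha_2,\dots$. The argument of Section~\ref{sec:background} shows that the points $\alpha_i/\Psi(\alpha_i)$, for $i\leq m$, satisfy condition (2). Bi-Perron units are dense in $(1,\infty)$, because there are stretch factors arbitrarily close to $1$ \cite{Pe} and their powers are again stretch factors. So we can choose bi-Perron units $\lambda_1,\dots,\lambda_m$ that satisfy condition (2) and
$$
\Bigl|\frac1{\log\lambda_i}-\Psi(\alpha_i)\Bigr|<\frac1m\qquad(i\leq m).
$$
Theorem~\ref{thm:main} gives a slice for each $m$. The corresponding functions $1/(h\circ\iota)$ are concave, and they converge to $\Psi$ at every rational point of $C$. Concave functions that converge on a dense subset of an open convex set converge uniformly on compact subsets \cite[Theorem 10.8]{Ro}.
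\end{proof}

\end{document}
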